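\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}

\title{A lower bound theorem for $d$-polytopes with almost any number of vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The minimum number of $k$-faces of a $d$-polytope with $n$ vertices has been studied in a series of papers, which now reaches $n=3d-1$. For each $d\ge4$ and each $k$, we determine this minimum exactly for a set of values of $n$ of density one. For all other $n$, we determine it up to an additive constant depending only on $d$. In the exact range, one polytope minimises all face numbers at once, and we characterise the minimisers when $dn$ is even and $2\le k\le\lceil d/2\rceil$.
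\end{abstract}
\maketitle

\section{Introduction}

How few faces of a given dimension can a polytope have, once its dimension and its number of vertices are fixed? Write $f_k(P)$ for the number of $k$-faces of a polytope $P$, and $\mu_k(n,d)$ for the minimum of $f_k$ over all $d$-polytopes with $n$ vertices. A polytope attaining this value is a \emph{minimiser}.

A vertex of a $d$-polytope is \emph{simple} if it lies in exactly $d$ edges, and the polytope is \emph{simple} if all its vertices are. The \emph{excess} $\xi(P)=2f_1(P)-df_0(P)$ \cite{PUY} is at least the number of nonsimple vertices.

Gr\"unbaum \cite[Sec.~10.2]{Gru} conjectured the value of $\mu_k(n,d)$ for $n\le2d$, and Xue \cite{Xue1} proved the conjecture. Pineda-Villavicencio and Yost \cite{PY} treated $n=2d+1$. They showed that for $d\ge4$ and $1\le k\le d-2$, every minimiser is a pentasm or has $d+2$ facets; see also \cite{Xue2}. The case $n=2d+2$ followed in \cite{PTWY}. The furthest result in this line is due to Pineda-Villavicencio and Wang.

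\begin{proposition}[\cite{PW}]
Let $P$ be a $d$-polytope with $2d+\ell$ vertices, $1\le\ell\le d-1$, and at least $d+3$ facets. For $k\in[1,d-2]$ there is the tight bound
\[f_k(P)\ge\binom{d+1}{k+1}+2\binom d{k+1}-\binom{d-\ell}{k+1}.\]
\end{proposition}

For unrestricted $n$, Hinman found the best bound proportional to $n$.

\begin{proposition}[\cite{Hin}]\label{prop:hinman}
Every $d$-polytope satisfies $f_k\ge\rho_kf_0$, where
$\rho_k=\frac12\bigl[\binom{\lceil d/2\rceil}k+\binom{\lfloor d/2\rfloor}k\bigr]$.
\end{proposition}

This bound is never attained for $k\ge2$, and it is void for $k>\lceil d/2\rceil$. Much more is known for simple polytopes, through the $g$-theorem and the comparison theorems of Kalai \cite{Kal} and Bj\"orner \cite{Bjo}. The difficulty is to control the nonsimple ones.

To state our result, fix $d\ge4$ and put $\delta=\lfloor d/2\rfloor$. A \emph{sequence} will mean a tuple of integers $\lambda=(\lambda_0,\dots,\lambda_{\delta-1})$ with $\lambda_0\ge\dots\ge\lambda_{\delta-1}\ge0$. Its \emph{degree} is its number of nonzero entries, and its \emph{weight} is $d+1-2\deg\lambda$. Order the sequences lexicographically, and let $I(p)$ be the finite set of those strictly preceding $p$.

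Given $n\ge d+1$, let $p=p(n)$ be the first sequence for which the total weight $n^+$ of $I(p)$ is at least $n$. Thus $n\le n^+\le n+d$. Let $g_a$ be the number of members of $I(p)$ of degree $a$, and define
\begin{equation}\label{eq:psi}
\psi_k(n,d)=\sum_{a=0}^{\delta}g_a\left[\binom{d+1-a}{k+1}-\binom a{k+1}\right].
\end{equation}
Call $n$ \emph{regular} if $p_0>p_1$ and $p_{\delta-1}\ge3d^3$. All but $O(N^{1-1/\delta})$ of the integers up to $N$ are regular (Section~\ref{sec:examples}). Implied constants always depend on $d$ alone.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $n\ge d+1$.
\begin{enumerate}
\item There is a constant $C(d)$ such that $|\mu_k(n,d)-\psi_k(n,d)|\le C(d)$ for all $k\in[1,d-1]$. For $k\le\lceil d/2\rceil$, every minimiser has excess at most $C(d)$.
\item If $n$ is regular and $dn$ is even, then $\mu_k(n,d)=\psi_k(n,d)$ for all $k\in[1,d-1]$. For each $k\in[2,\lceil d/2\rceil]$, the minimisers are precisely the simple polytopes with $g$-vector $(g_0,\dots,g_\delta)$.
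\item If $n$ is regular and $dn$ is odd, then $\mu_k(n,d)=\psi_k(n,d)$ for all $k\in[2,d-1]$, and $\mu_1(n,d)=\psi_1(n,d)-1$. One polytope attains all these values. For each $k\in[2,\lceil d/2\rceil]$, every minimiser has excess $d-2$ or $d$.
\end{enumerate}
\end{theorem}

The new content lies in the range $d\ge5$, $2\le k\le d-2$. For edges, facets and dimension four, see \cite{PUY}, \cite{SZ} and \cite[Sec.~10.4]{Gru}. Regular numbers are large, so the exact statements complement those for $n\le 3d-1$ and do not reprove them. Regularity cannot be replaced by the assumption that $n$ is large (Proposition~\ref{prop:sharp}).

The paper is arranged as follows. Section 2 contains the extremal examples, some numerical lemmas, and the theorem of Karu on which we rely. In Section 3 we strengthen Proposition~\ref{prop:hinman}, showing that each unit of excess costs a definite number of faces. In Section 4 we show that, for regular $n$, this cost exceeds anything that nonsimple vertices can save.

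\section{Preliminaries}

We refer to \cite{Zie} for terminology, and for the theorems of Macaulay and Kruskal--Katona. We often use the fact that the vertices of a polytope in an open halfspace induce a connected subgraph.

\subsection{The simple examples}\label{sec:examples}
Identify $\lambda$ with the monomial $x_{\lambda_0}\cdots x_{\lambda_{\delta-1}}$, where $x_0=1$. Then $I(p)$ is closed under division. The $g$-theorem \cite{BL,Sta} says that the $g$-vectors of simple $d$-polytopes are exactly the degree counts of nonempty finite sets of monomials of degree at most $\delta$ that are closed under division. The face numbers are then given by \eqref{eq:psi}. So some simple polytope has $n^+$ vertices and $\psi_k=\psi_k(n,d)$ faces of each dimension $k$.

For each $l$ with $p_l>0$, the $l$th \emph{block} of $I(p)$ consists of the members that first differ from $p$ in position $l$. It is the product of one monomial of degree $l$ with all monomials of degree at most $\delta-l$ in $p_l-1$ variables. Let $c(q,e)$ be the number of facets of the cyclic $e$-polytope with $e+q$ vertices. Summing over blocks, and using Vandermonde's identity, gives
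\begin{equation}\label{eq:cascade}
n^+=\sum_{l:\,p_l>0}c(p_l,d-2l),\qquad
\psi_{d-r}=\sum_{l:\,p_l>0}\binom{d-l+p_l}{r-l}\quad(1\le r\le\delta).
\end{equation}

In particular, $n\le N$ implies $p_0=O(N^{1/\delta})$. Only $O(N^{1-1/\delta})$ such sequences have $p_0=p_1$ or $p_{\delta-1}<3d^3$, and each equals $p(n)$ for at most $d+1$ values of $n$. This proves the estimate for irregular numbers.

If $n$ is regular, the last member of $I(p)$ has degree $\delta$. Its weight is $1$ for even $d$. For odd $d$ its weight is $2$, and all weights are even. Hence $n^+=n$ if $dn$ is even, and $n^+=n+1$ if $dn$ is odd.

\subsection{An example with an odd number of vertices}
The next construction is a degenerate version of that of Billera and Lee \cite{BL}.

\begin{lemma}\label{lem:odd}
If $d$ is odd and $p_0>p_1>0$, then some $d$-polytope has $f$-vector $(n^+-1,\psi_1-1,\psi_2,\dots,\psi_{d-1})$.
\end{lemma}

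\begin{proof}
Put $m=p_0+d+2$, $t_1=4d$ and $t_{i+1}=t_i^{d+2}$. The polynomials of degree at most $d+1$ that are nonnegative at $t_1,\dots,t_m$ form a cone over a simple $(d+1)$-polytope $Q$, dual to a cyclic polytope. Represent its vertices by polynomials with leading coefficient $\pm1$. By Gale's evenness condition, the monic ones vanishing at $t_1$ are
\[F_\lambda=q_1\prod_{l=0}^{\delta-1}q_{b_l+\lambda_l}\qquad(\lambda_0\le p_0+1),\]
where $q_i=(t-t_i)(t-t_{i+1})$ and $b_l=2(\delta-l)+1$.

Adjacent vertices differ in one root. So if $F_\lambda$ and $F_{\lambda'}$ are adjacent, then $\lambda$ and $\lambda'$ are comparable entry by entry. To reach a smaller sequence, one must drop the larger root of a factor $q_{b_l+\lambda_l}$ with $\lambda_l>0$, and add the point just before its run of consecutive roots. Thus $F_\lambda$ has exactly $\deg\lambda$ earlier neighbours.

For $a\in[1,\delta]$, put $u_a=t_{b_{a-1}}$. Then $F_\lambda(u_a)$ is zero if $\deg\lambda<a$, and positive if $\deg\lambda=a$. We claim that
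\begin{equation}\label{eq:ratio}
F_\lambda(u_a)\le\frac{F_\nu(u_a)}{2d}\quad\text{if $\deg\nu=a$ and $(\lambda_0,\dots,\lambda_{a-1})<(\nu_0,\dots,\nu_{a-1})$.}
\end{equation}
Let $l$ be the first position of disagreement, put $i=b_l+\lambda_l$, and cancel the factors belonging to earlier positions. What remains of $F_\lambda(u_a)$ is at most $t_{i+1}^{d+1}$. What remains of $F_\nu(u_a)$ is at least $t_{i+2}-u_a\ge t_{i+2}/2$. This proves \eqref{eq:ratio}.

Let $\nu^a$ be the first sequence of degree $a$ outside $I(p)$. Consider the linear functional
\[Z(F)=2F(t_1)+\sum_{a=1}^\delta\kappa_a\frac{F(u_a)}{F_{\nu^a}(u_a)}-(\text{coefficient of $t^{d+1}$ in $F$}),\]
at first with every $\kappa_a=2$. By \eqref{eq:ratio}, $Z(F_\lambda)\le\delta/d-1<0$ for $\lambda\in I(p)$. If $\lambda\notin I(p)$ has degree $a$, the $a$th quotient is at least $1$, so $Z(F_\lambda)>0$. Every other vertex has leading coefficient $-1$ or has $F(t_1)\ge1$, so $Z$ is positive there too. Hence a hyperplane cuts off exactly the vertices indexed by $I(p)$. The same argument applies to each nonempty initial segment of $I(p)$.

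Now let a face of $Q$ contain $F_\lambda$, where $\lambda\in I(p)$. By connectivity, it contains an earlier vertex if and only if one of its edges at $F_\lambda$ leads to an earlier vertex. Likewise, all its other vertices are earlier if and only if all those edges lead to earlier vertices. So $\sum_ag_a\binom{d+1-a}{k+1}$ faces of dimension $k+1$ have a vertex in $I(p)$, and $\sum_ag_a\binom a{k+1}$ have all their vertices there. Exactly $\psi_k$ of them therefore have vertices both in and outside $I(p)$.

Finally put $\nu=\nu^2$. Since $p_0>p_1>0$, we have $\nu_0\le p_0$ and $(\nu_0,0,\dots,0)\in I(p)$. By \eqref{eq:ratio}, we can lower $\kappa_2$ to a value in $[\frac12,1]$ for which $Z(F_\nu)=0$, and no other vertex changes sign. The neighbours of $F_\nu$ in $I(p)$ are precisely its two earlier neighbours. Of the faces just counted, the only ones with no positive vertex are the two edges to these neighbours and the $2$-face they span. The section of $Q$ by $Z=0$ thus loses two vertices and one edge from our count, and gains the vertex $F_\nu$.
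\end{proof}

\subsection{Shadows}
Let $\partial_s(A)$ be the number of sequences of degree at most $s$ among the first $A$ sequences, with $\partial_s(A)=0$ for $A\le0$. If $x_0$ is regarded as a variable, Macaulay's theorem takes the following form.

\begin{proposition}[Macaulay]\label{prop:mac}
Let $B$ be a commutative graded $\R$-algebra, finitely generated in degree one, and let $s\le i\le\delta$. If $\dim B_i\ge\partial_i(A)$, then $\dim B_s\ge\partial_s(A)$.
\end{proposition}

For $s\le\delta$, put $H^*_s=\sum_{a\le s}(s-a+1)g_a$. These are the partial sums of the $h$-vector of the simple example, and $n^+=H^*_\delta+H^*_{d-1-\delta}$.

\begin{lemma}\label{lem:shadow}
Let $A=H^*_\delta$, $s<\delta$ and $j\ge0$.
\begin{enumerate}
\item $H^*_s=\partial_s(A)$.
\item $\partial_s(A)-\partial_s(A-j)=O(j^{1-1/\delta})$.
\item If $n$ is regular, this difference is at most $j(6d^2)^{s-\delta}$, and it is zero when $j\le3d^3$.
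\end{enumerate}
\end{lemma}

\begin{proof}
(i) Obtain $p'$ from $p$ by adding $1$ to each nonzero entry. A sequence lies in $I(p')$ if and only if subtracting $1$ from its nonzero entries gives a member of $I(p)$. A member of degree $a$ arises in this way from exactly one sequence of each degree $a,\dots,\delta$. So $|I(p')|=A$, and $H^*_s$ members of $I(p')$ have degree at most $s$.

(ii) Take the first $A-j$ monomials of degree $\delta$ in one set of variables, and the first $j$ in a disjoint set. Macaulay's theorem gives $\partial_s(A)\le\partial_s(A-j)+\partial_s(j)$. The first $j$ sequences have entries $O(j^{1/\delta})$, whence $\partial_s(j)=O(j^{1-1/\delta})$.

(iii) The last $p_{\delta-1}$ members of $I(p')$ have degree $\delta$, which gives the second assertion.

For the first, each block of $I(p')$ is a copy of the distributive lattice of weakly decreasing $m$-tuples with entries in $[0,q]$, where $m\le\delta$ and $q\ge3d^3$. Put $e=\delta-s$. The tuples with at least $e$ zeros form a down-set. It is empty if $e>m$, and otherwise has density
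\[\binom{q+m-e}{m-e}\Big/\binom{q+m}m\le(\delta/q)^e\le(6d^2)^{-e}.\]
By the FKG inequality \cite{FKG}, a down-set of a finite distributive lattice has no greater density in an up-set than in the whole lattice. The last $j$ members of $I(p')$ meet each block in an up-set, and the result follows.
\end{proof}

\begin{lemma}\label{lem:high}
If a $d$-polytope has $f_{d-\delta}\ge\psi_{d-\delta}-j$ for an integer $j\ge0$, then $f_k\ge\psi_k-2^\delta j$ for all $k\in[d-\delta,d-1]$.
\end{lemma}

\begin{proof}
Wegner \cite{Weg} proved that the $f$-vector of a polyhedral complex is the $f$-vector of a simplicial complex. Applied to the boundary of the dual polytope, this gives a simplicial complex with $f_{d-r}$ faces of cardinality $r$. Add $j$ new faces of cardinality $\delta$, together with their subsets. For $r=\delta$, the second formula in \eqref{eq:cascade} is the binomial expansion of $\psi_{d-\delta}$. The Kruskal--Katona theorem therefore gives at least $\psi_{d-r}$ faces of each cardinality $r\le\delta$.
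\end{proof}

\subsection{The result of Karu}
Fix a $d$-polytope $P\subset\R^d$; from now on, faces are nonempty. Let $S$ be the symmetric algebra of $\R^d$, with vectors in degree one and maximal graded ideal $\fm$. For a face $G$, let $S_G$ be the quotient of $S$ by the ideal generated by the vectors parallel to $G$. This is the ring of polynomial functions on the normal cone of $G$.

Call a set of faces \emph{open} if it is closed under passing to larger faces. Open sets correspond to subfans of the normal fan. Put $U_G=\{G':G'\supseteq G\}$ and $U_G^\circ=U_G\setminus\{G\}$. The conewise polynomial functions form a sheaf $\cA$ with $\cA(U_G)=S_G$. The support function $\omega$ of $P$ is a global section of degree one. A sheaf is \emph{flabby} if its restriction maps are onto.

\begin{proposition}[\cite{BBFK,BrL,Kar}]\label{prop:karu}
There is a flabby sheaf $\cL$ of graded $\cA$-modules with the following properties. The module $\cL(\{P\})$ is $\R$, in degree zero, and each $\cL(U_G)$ is free over $S_G$. If $L$ is the module of global sections and $s\le d/2$, then $\omega^{d-2s}$ maps $(L/\fm L)_s$ isomorphically onto $(L/\fm L)_{d-s}$.
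\end{proposition}

If the cones of an open set $U$ are simplicial, then $\cA(U)$ is their Stanley--Reisner ring \cite{Bil}. In that case $\cA$ is flabby on $U$, and $\cA(U)$ is generated in degree one, with Hilbert series $\sum_{G\in U}(t/(1-t))^{\codim G}$. If $P$ is simple, the ring of global sections is free over $S$.

\section{Polytopes with nonsimple vertices}

We attach to $P$ a graded module which records its face numbers. It is a real form of Brion's equivariant Chow group of a toric variety \cite{Bri}; we prove the properties that we need.

Let $[G]$ be Lebesgue measure on the face $G$, viewed as a distribution on $\R^d$. Let $S$ act by differentiation, and let $M$ be the $S$-module generated by all the $[G]$. For a vector $u$ parallel to $G$, the divergence theorem gives
\begin{equation}\label{eq:div}
u[G]=\sum_F\langle u,n_{F,G}\rangle[F],
\end{equation}
where $F$ runs over the facets of $G$ and $n_{F,G}$ is the inner unit normal of $F$ in $G$.

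Identify $S_G$ with the symmetric algebra of the space orthogonal to $G$. Then, as a vector space,
\[M=\bigoplus_GS_G[G].\]
Indeed, these spaces span $M$ by \eqref{eq:div} and induction on dimension. A nontrivial relation is impossible, as one sees near a relative interior point of a maximal face occurring in it. So the relations \eqref{eq:div} present $M$, and $M$ is graded by $\deg[G]=\codim G$. Adding the faces in order of dimension filters $M$ by submodules with quotients $S_G(-\codim G)$. Hence the Hilbert series of $M$ is
\begin{equation}\label{eq:hilb}
\sum_{k=0}^df_k(P)\Bigl(\frac t{1-t}\Bigr)^{d-k}.
\end{equation}

For an open set $U$, let $M(U)=\bigoplus_{G\in U}S_G[G]$ be the quotient of $M$ by the submodule generated by the other faces. This defines a flabby sheaf. By \eqref{eq:div}, vectors parallel to $G$ annihilate $M(U_G)$, so it is a sheaf of $\cA$-modules. In particular, $\omega$ acts $S$-linearly on $M$.

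\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item For $s\le d/2$, the element $\omega^{d-2s}$ maps $(M/\fm M)_s$ onto $(M/\fm M)_{d-s}$.
\item If the cones of a nonempty open set $U$ are simplicial, then $M(U)\cong\cA(U)$ as graded $S$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct a graded morphism of sheaves $\phi:\cL\to M$, starting from $\phi(1)=[P]$. Once $\phi$ is defined on $U_G^\circ$, it extends to $U_G$, because $\cL(U_G)$ is free and $M(U_G)\to M(U_G^\circ)$ is onto.

We claim that for each $G$ there is a homogeneous $a_G\in\cL(U_G)$ which vanishes on $U_G^\circ$ and has $\phi(a_G)=[G]$. This is clear for $G=P$. Otherwise choose a face $G'$ having $G$ as a facet, and argue by induction on codimension. Extend $a_{G'}$ by zero to $U_G^\circ$, and then to a homogeneous section $a$ on $U_G$. The difference $\phi(a)-[G']$ lies in $S_G[G]$ and has degree $\codim G-1$, so it is zero. The vector $u=n_{G,G'}$ is parallel to $G'$, so $ua$ vanishes on $U_G^\circ$. By \eqref{eq:div}, $\phi(ua)=[G]$ in $M(U_G)$. This proves the claim.

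It follows by induction on $|U|$ that $\cL(U)\to M(U)$ is onto for every open $U$. To see this, remove a minimal face $G$ from $U$. By induction and flabbiness, any element of $M(U)$ differs from an element of the image by a member of $S_G[G]$. The latter is the image of a multiple of $a_G$, extended by zero.

Now (i) follows from Proposition~\ref{prop:karu}. For (ii), apply the same argument on $U$ with $\cA$ in place of $\cL$. The resulting surjection is an isomorphism, since the two Hilbert series agree.
\end{proof}

For a vertex $v$ of $G$, let $e_v[G]$ be the Laplace transform $\int e^{-\langle x,u\rangle}\,du$ of the cone spanned by $G-v$. This is a nonzero homogeneous rational function of $x$. Put $e_v[G]=0$ if $v\notin G$. These functions satisfy \eqref{eq:div}, so $e_v$ extends to an $S$-linear map from $M$ to the fraction field of $S$.

We now cut $M$ down by linear forms, much as in algebraic shifting. Put $M^0=M$. Given $M^c$, let $T^c$ be its largest submodule of finite length, and for $c<d$ put
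\[M^{c+1}=(M^c/T^c)\big/\theta_{c+1}(M^c/T^c).\]
Here $\theta_1,\dots,\theta_d$ is a basis of $\R^d$, with $\theta_{c+1}$ a nonzerodivisor on $M^c/T^c$. We also require that the edge directions of $P$, and the numerators and denominators of the nonzero $e_v[G]$, remain nonzero modulo $\theta_1,\dots,\theta_{d-1}$. Each choice only has to avoid finitely many proper subspaces. Since $\omega$ is $S$-linear, it acts on all these modules.

Write $z=\theta_d$ and $T=T^{d-1}$, and define
\[h_s=\dim M^d_s,\qquad H_s=h_0+\dots+h_s,\qquad\tau_s=\dim T_s.\]
The module $\overline M=M^{d-1}/T$ is free over $\R[z]$, with $h_s$ generators in degree $s$. So $\dim\overline M_s=H_s$. An $S$-linear map from $M$ factors through $\overline M$ whenever $\theta_1,\dots,\theta_{d-1}$ annihilate its target and $z$ acts injectively there. If $P$ is simple, then $M$ is free by Lemma~\ref{lem:lift}(ii), and $h$ is the usual $h$-vector.

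\begin{lemma}\label{lem:count}
We have $h_s=0$ for $s>d$ and $\tau_s=0$ for $s>d-1$. For $k\in[0,d]$,
\[f_k(P)\ge\sum_{s=0}^dh_s\binom{d-s}k+\sum_{s=0}^{d-1}\tau_s\binom{d-1-s}{k-1},\]
with equality for $k=0$ and $k=1$.
\end{lemma}

\begin{proof}
We show that all local cohomology modules of $M^c$ at $\fm$ vanish in degrees greater than $c$. For $c=0$, this holds for each $S_G(-\codim G)$, and hence for $M$. The property passes from $M^c$ to $K=M^c/T^c$. The long exact sequence of $0\to K(-1)\to K\to M^{c+1}\to0$ then gives it for $c+1$. In particular $T^c$, which is the zeroth local cohomology module, lives in degrees $0,\dots,c$.

Since $T^d=M^d$, the Hilbert series of $M$ is $\sum_{c,s}(\dim T^c_s)\,t^s/(1-t)^c$. With $x=t/(1-t)$, we have $t^s/(1-t)^c=x^s(1+x)^{c-s}$. Comparison with \eqref{eq:hilb} yields
\[f_k(P)=\sum_{0\le s\le c\le d}(\dim T^c_s)\binom{c-s}{d-k-s}.\]
Keep the terms with $c\ge d-1$. The others are nonnegative, and they vanish when $k\le1$.
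\end{proof}

The failure of the Dehn--Sommerville relations is measured by
\[\varepsilon_s=H_s+H_{d-1-s}-f_0(P)\qquad(0\le s\le d-1).\]

\begin{lemma}\label{lem:excess}
\begin{enumerate}
\item $0\le\varepsilon_0\le\dots\le\varepsilon_\delta$, and $\varepsilon_s=\varepsilon_{d-1-s}$.
\item $\xi(P)\le d\varepsilon_\delta+2d(\tau_0+\dots+\tau_\delta)$.
\item If $P$ is nonsimple, then $\varepsilon_1\ge1$ and $\xi(P)\ge d-2$.
\end{enumerate}
\end{lemma}

The last inequality is the excess theorem of \cite{PUY}.

\begin{proof}
(i) The module $M^d$ is a quotient of $M/\fm M$, compatibly with $\omega$. By Lemma~\ref{lem:lift}(i), $\Delta_s:=h_s-h_{d-s}\ge0$ for $s<d/2$. Since $f_0=\sum h_s$, we have $\varepsilon_s=\Delta_0+\dots+\Delta_s$ for these $s$. The symmetry is clear, and it gives $\varepsilon_\delta=\sum_{s<d/2}\Delta_s$ for either parity of $d$.

(ii) Put $r_s=\dim(T/zT)_s\le\tau_s$. As $\overline M$ is free, $M^{d-1}/zM^{d-1}$ has dimension $h_s+r_s$ in degree $s$. This module is also a quotient of $M/\fm M$, so $r_{d-s}\le r_s+\Delta_s$ for $s<d/2$. Over $\R[z]$, a generator of $T$ of degree $s$ spans at most $d-s$ dimensions. Thus
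\[\dim T\le\sum_{s\le\delta}(d-s)r_s+\sum_{s<d/2}s(r_s+\Delta_s)\le d\sum_{s\le\delta}\tau_s+\sum_{s<d/2}s\Delta_s.\]
The equality cases of Lemma~\ref{lem:count} give
\begin{equation}\label{eq:xi}
\xi(P)=\sum_{s<d/2}(d-2s)\Delta_s+2\dim T,
\end{equation}
and (ii) follows.

(iii) Order the vertices by a generic linear functional. Suppose that each vertex $v$ in a set $W$ is the lowest vertex of a face $G_v$ of codimension at most $s$. Modulo $\theta_1,\dots,\theta_{d-1}$, the matrix $(e_w[G_v])_{v,w\in W}$ is triangular with nonzero diagonal. So the $[G_v]$ are independent over $\R[z]$ in $\overline M$, and $H_s\ge|W|$. The same holds with ``highest'' in place of ``lowest''.

A vertex with at most one downward edge is the lowest vertex of some facet. A vertex with at least two downward edges is the highest vertex of some $2$-face, by connectivity in its vertex figure.

Now let $v$ be nonsimple. Its vertex figure is not a simplex, so some facet $F$ containing $v$ omits two edges at $v$. Choose the functional so that the vertices of $F$ lie above all others, with $v$ lowest among them. Then $v$ is both the lowest vertex of a facet and the highest vertex of a $2$-face. Hence $H_1+H_{d-2}\ge f_0+1$. Finally, \eqref{eq:xi} gives $\xi(P)\ge(d-2)\varepsilon_1$.
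\end{proof}

The module $M$ need not be a ring, so Macaulay's theorem does not apply to it directly. The next lemma bounds the discrepancy.

\begin{lemma}\label{lem:ring}
If $P$ has $y$ nonsimple vertices, then there is a graded algebra $B$ (possibly zero), generated in degree one, with $H_s-y\le\dim B_s\le H_s$ for all $s$.
\end{lemma}

\begin{proof}
Let $X$ be the set of simple vertices. If $X$ is empty, take $B=0$. Otherwise let $U=\bigcup_{v\in X}U_v$; its cones are simplicial. Reducing the polynomial on each maximal cone modulo $\theta_1,\dots,\theta_{d-1}$ gives a ring homomorphism $\cA(U)\to\R[z]^X$. Let $B$ be its image.

For $v\in X$, the product of the edge directions at $v$ vanishes on the boundary of the normal cone of $v$. So it extends by zero to a member of $\cA(U)$. Hence $B$ has rank $|X|$ over $\R[z]$. By Lemma~\ref{lem:lift}(ii), $B$ is a quotient of $M$, and therefore of $\overline M$. The kernel of $\overline M\to B$ is a free graded $\R[z]$-module of rank $f_0-|X|=y$. It has dimension at most $y$ in each degree.
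\end{proof}

For $k\in[1,\lceil d/2\rceil]$, put
\[w_s=\binom{d-1-s}{k-1}\quad(0\le s\le d-1),\qquad\gamma_s=w_s-w_{d-1-s}\quad(s<\delta).\]
Then $w_\delta\ge1$ and $\gamma_s\ge0$, with $\gamma_s>0$ if $k\ge2$. Also $w_{s-1}\le dw_s$ for $1\le s\le\delta$, so $\gamma_s\le d^{\delta-s}w_\delta$.

\begin{proposition}\label{prop:key}
For $k\in[1,\lceil d/2\rceil]$,
\[f_k(P)\ge\rho_kf_0(P)+\sum_{s<\delta}\gamma_sH_s+\Gamma\]
for a number $\Gamma\ge w_\delta\,\xi(P)/(2d)$. If $P$ is nonsimple and $k\ge2$, then also $\Gamma\ge\rho_k$, with equality only if $\xi(P)\le d$.
\end{proposition}

\begin{proof}
The bound in Lemma~\ref{lem:count} equals $\sum_{s=0}^{d-1}(H_s+\tau_s)w_s$. Put $m_s=\min(w_s,w_{d-1-s})$. Then $w_s=m_s+\gamma_s$ for $s<\delta$, and $w_s=m_s$ otherwise. Moreover $\sum_sm_s=2\rho_k$. By the symmetry of $m_s$, we have $\sum_sH_sm_s=\frac12\sum_s(f_0+\varepsilon_s)m_s$. So the inequality holds with
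\[\Gamma=\frac12\sum_s\varepsilon_sm_s+\sum_s\tau_sw_s\ \ge\ w_\delta\Bigl(\frac{\varepsilon_\delta}2+\sum_{s\le\delta}\tau_s\Bigr)\ \ge\ \frac{w_\delta\,\xi(P)}{2d},\]
where we used Lemma~\ref{lem:excess}(i) and (ii).

If $k\ge2$, then $m_0=m_{d-1}=0$. If $P$ is nonsimple, then $\varepsilon_s\ge1$ for $1\le s\le d-2$, so $\Gamma\ge\rho_k$. Equality forces $\varepsilon_\delta=1$ and $\tau_s=0$ for $s\le\delta$, whence $\xi(P)\le d$.
\end{proof}

\section{Main result}

It remains to compare the term $\Gamma$ with the loss allowed by Lemma~\ref{lem:ring}.

\begin{theorem}\label{thm:lower}
Let $P$ be a $d$-polytope with at least $n$ vertices, and let $k\in[1,\lceil d/2\rceil]$.
\begin{enumerate}
\item $f_k(P)\ge\psi_k+\xi(P)/(4d)-O(1)$.
\item If $n$ is regular, $k\ge2$ and $P$ is simple, then $f_k(P)\ge\psi_k$. Equality holds only if $P$ has $g$-vector $(g_0,\dots,g_\delta)$.
\item If $n$ is regular, $k\ge2$ and $P$ is nonsimple, then $f_k(P)\ge\psi_k+\rho_k(n+1-n^+)$. Equality holds only if $\xi(P)\le d$.
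\end{enumerate}
\end{theorem}

\begin{proof}
Apply the rearrangement in Proposition~\ref{prop:key} to the symmetric $h$-vector of the simple example. It gives $\psi_k=\rho_kn^++\sum_{s<\delta}\gamma_sH^*_s$. Therefore
\begin{equation}\label{eq:compare}
f_k(P)-\psi_k\ge\rho_k(f_0(P)-n^+)+\Gamma-\Lambda,\qquad\Lambda:=\sum_{s<\delta}\gamma_s(H^*_s-H_s).
\end{equation}
Let $y$ and $B$ be as in Lemma~\ref{lem:ring}, so that $y\le\xi(P)$. Put $A=H^*_\delta$. Let $j=2y$ if $n$ is regular, and $j=2y+d$ otherwise. We claim that
\begin{equation}\label{eq:H}
H_s\ge\partial_s(A-j)\qquad(s<\delta).
\end{equation}

Suppose first that $d$ is odd. Then $2H_\delta\ge n$ and $2A=n^+$, so $H_\delta\ge A-\lfloor(n^+-n)/2\rfloor$. Thus $\dim B_\delta\ge A-j$, and Proposition~\ref{prop:mac} gives \eqref{eq:H}.

Now suppose that $d$ is even. If $\dim B_{\delta-1}\ge H^*_{\delta-1}=\partial_{\delta-1}(A)$, then Proposition~\ref{prop:mac} gives $H_s\ge\partial_s(A)$. Otherwise $H_{\delta-1}<H^*_{\delta-1}+y$, and
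\[\dim B_\delta\ge H_\delta-y\ge n-H_{\delta-1}-y>A-(n^+-n)-2y\ge A-j.\]
Again \eqref{eq:H} follows.

(i) By \eqref{eq:H} and Lemma~\ref{lem:shadow}(ii), $\Lambda\le O\bigl((2\xi(P)+d)^{1-1/\delta}\bigr)\le\xi(P)/(4d)+O(1)$. Since $\Gamma\ge\xi(P)/(2d)$ and $f_0(P)-n^+\ge-d$, the assertion follows from \eqref{eq:compare}.

(ii) Here $j=0$, so $H_s\ge H^*_s$ for $s<\delta$. Also $f_0(P)\ge n^+$, because $df_0(P)$ is even. Hence $f_k(P)\ge\psi_k$. Equality forces $f_0(P)=n^+$ and $H_s=H^*_s$ for all $s<\delta$. These numbers determine the $g$-vector.

(iii) If $2y\le3d^3$, then $\Lambda\le0$ by Lemma~\ref{lem:shadow}(iii). Both assertions then follow from \eqref{eq:compare} and Proposition~\ref{prop:key}. If $2y>3d^3$, the same lemma gives
\[\Lambda\le2yw_\delta\sum_{e\ge1}\Bigl(\frac d{6d^2}\Bigr)^e=\frac{2yw_\delta}{6d-1}.\]
Consequently
\[\Gamma-\Lambda\ge yw_\delta\Bigl(\frac1{2d}-\frac2{6d-1}\Bigr)\ge\frac{yw_\delta}{7d}>\frac{3d^2}{14}w_\delta>\frac d2w_\delta\ge\rho_k.\]
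The last step holds because each $m_s$ is at most $w_\delta$. So in this case the inequality in (iii) is strict.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Theorem~\ref{thm:lower}(i) and Lemma~\ref{lem:high} give $\mu_k\ge\psi_k-O(1)$ for every $k$. For the reverse inequality, we may assume that $n$ is large.

If $dn$ is even, delete from $I(p)$ sequences of degree $\delta$ with total weight $n^+-n$. The $g$-theorem gives a simple polytope with $n$ vertices and $f_k\le\psi_k(n,d)$.

If $dn$ is odd, take such a polytope with $n-d+2$ vertices. Cut off one vertex by a hyperplane that passes through one of its neighbours and crosses its other edges close to it. This adds $d-2$ vertices. All new faces lie in the new facet, which is a simplex. As $\psi_k$ is nondecreasing in $n$, we obtain $\mu_k\le\psi_k+O(1)$.

Theorem~\ref{thm:lower}(i) now bounds the excess of the minimisers.

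(ii), (iii) The simple example and the polytope of Lemma~\ref{lem:odd}, respectively, have $n$ vertices and the stated face numbers. For $k=1$, the lower bound is $\xi\ge0$ when $dn$ is even. When $dn$ is odd, the excess is odd, and the bound is $\xi\ge d-2$. For $2\le k\le\lceil d/2\rceil$, Theorem~\ref{thm:lower}(ii) and (iii) give the lower bound and the statements about minimisers. Lemma~\ref{lem:high}, with $j=0$, covers the remaining values of $k$.
\end{proof}

One might hope that simple polytopes are minimisers for all large $n$ with $dn$ even. This is false, because the truncation which turns a prism into the pentasm of \cite{PY} remains advantageous for infinitely many $n$.

\begin{proposition}\label{prop:sharp}
Let $d\ge16$ be even, and let $n=c(q,d)+d$ with $q$ sufficiently large. Then no simple polytope attains $\mu_2(n,d)$.
\end{proposition}

\begin{proof}
Put $E=f_2-\binom\delta2f_0$, $\ell_a=d+1-2a$ and $\eta_a=(\ell_a^3-\ell_a)/24$. By \eqref{eq:psi}, a simple polytope with $g$-vector $g'$ has $f_0=\sum g'_a\ell_a$ and $E=\sum g'_a\eta_a$. Let $Q$ be the dual of the cyclic $d$-polytope with $d+q$ vertices, and let $g^\circ$ be its $g$-vector.

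Truncate a vertex of $Q$, and let $v$ be a vertex of the new simplex facet. Cut off $v$ by a hyperplane through $d-2$ of its neighbours in that facet, crossing its other two edges close to $v$. This second cut increases each $f_k$ by $\binom{d-1}k$. The result has $n$ vertices and, since $d\ge16$,
\[E=E(Q)+\eta_1+\binom{d-1}2-\binom\delta2<E(Q)+\eta_1+\eta_2.\]

Now consider a simple polytope with $n$ vertices, so that $\sum(g'_a-g^\circ_a)\ell_a=d$. Suppose first that $g'_a\ge g^\circ_a$ for all $a<\delta$. By Macaulay's theorem, the number of vertices forces $g'_1>g_1^\circ$, and moreover $g'_1\ge g_1^\circ+2$ or $g'_2>g_2^\circ$. As $\eta_\delta=0$, we get $E\ge E(Q)+\eta_1+\eta_2$.

Otherwise, let $b<\delta$ be the least index with $g'_b<g_b^\circ$. Macaulay's theorem gives $g'_a<g_a^\circ$ for $b\le a\le\delta$, and $g'_\delta\le g_\delta^\circ-(q-1)$. Put $\kappa=\eta_b/\ell_b\ge1/3$. Then
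\[E-E(Q)=\kappa d+\sum_a(g'_a-g_a^\circ)(\eta_a-\kappa\ell_a).\]
Every summand is nonnegative, because $\eta_a/\ell_a$ decreases with $a$. The last one is at least $(q-1)/3$. So again $E\ge E(Q)+\eta_1+\eta_2$ once $q$ is large.
\end{proof}

For general irregular $n$, the exact value of $\mu_k(n,d)$ remains open, within the bounded range left by Theorem~\ref{thm:main}(i). We conjecture that nonsimple vertices give no advantage above the middle dimension: if $n\ge2d$ and $k>\lceil d/2\rceil$, then every $d$-polytope with at least $n$ vertices has at least $\psi_k(n,d)$ faces of dimension $k$.

\end{document}
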